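\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{convention}[thm]{Convention}
\newcommand{\ov}{\overline}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\one}{\mathbf 1}
\newcommand{\db}{\bar\partial}
\newcommand{\vir}{{\rm vir}}
\newcommand{\sP}{\mathsf P}
\newcommand{\sG}{\mathsf G}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title{The Gauged Witten Equation and the Mirror Map in All Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
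We express the correlation functions of Tian and Xu's symplectic gauged linear sigma model through Gromov--Witten invariants, in every genus, for complete intersections in smooth projective GIT quotients of vector spaces. The relation they conjectured holds for Fano models. It is false for the quintic threefold, where a descendant term has to be added.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to determine the quantum correction between the gauged linear sigma model (GLSM), as Tian and Xu constructed it by gauge theory, and the nonlinear sigma model. They predicted that the correction is a single cohomology class, which counts pointlike instantons. We show that it is a polynomial in the cotangent class $\psi$, and that the terms containing $\psi$ cannot be left out.

\subsection{The GLSM and Gromov--Witten invariants}

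The input of Witten's model \cite{Witten} is a K\"ahler manifold $V$ with an action of a reductive group $G=K_{\mb C}$, an invariant holomorphic function $W$, and a moment map $\mu$. In a geometric phase with free action, the classical vacuum
\[
X=({\rm Crit}\,W\cap\mu^{-1}(0))/K
\]
is a compact K\"ahler manifold. Tian and Xu \cite{TX1,TX2} constructed virtual cycles on the moduli spaces $\ov{\mc M}_{g,n}(V,d)$ of the gauged Witten equation. These define correlation functions
\[
\langle\cdots\rangle^{\rm GLSM}_{g,n}:H^*(X;\Lambda)^{\otimes n}\to H_*(\ov{\mc M}_{g,n};\Lambda)
\]
over a Novikov ring $\Lambda$. We write $q^d\in\Lambda$ for the weight of the degree $d$.

In \cite{TX3} they defined a class ${\mf c}\in H^*(X;\Lambda_+)$ by counting solutions on the plane. This was meant as the first step towards the following statement, in which Gromov--Witten classes are pushed forward to $\ov{\mc M}_{g,n}$.

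\begin{conj}[Tian--Xu]\label{conj}
For $2g+n\geq3$,
\begin{equation}\label{eq:conj}
\langle\alpha_1,\dots,\alpha_n\rangle^{\rm GLSM}_{g,n}=\sum_{k\ge0}\frac1{k!}\langle\alpha_1,\dots,\alpha_n,{\mf c},\dots,{\mf c}\rangle^{\rm GW}_{g,n+k}.
\end{equation}
\end{conj}

The conjecture extends Salamon's quantum Kirwan map conjecture, which concerns $W=0$; see \cite{GS,Woodward}. We treat {\bf complete intersection models} (Definition \ref{def:model}). Here $V=V_0\oplus E^*$ is a vector space, $G$ need not be abelian, and $W(x,p)=\langle p,F(x)\rangle$. The standard models of projective complete intersections are of this form, and $E=0$ is allowed.

Our first result identifies the virtual cycle. Let $Q_{g,n}(X,d)$ be the moduli stack of stable quasimaps \cite{CKM}. Orientations are fixed in Convention \ref{conv}.

\begin{thm}\label{thm:A}
For every complete intersection model and all $g,n,d$ with $n\ge1$ and $2g+n\ge3$, the classes $[\ov{\mc M}_{g,n}(V,d)]^\vir$ and $[Q_{g,n}(X,d)]^\vir$ have the same image in $H_*(X^n\times\ov{\mc M}_{g,n};{\mb Q})$.
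\end{thm}

Let $I(q,z)$ be the small $I$-function of the model \cite{CK14}. Let
\[
{\mf m}(z)=[\,zI(q,z)-z\,]_+
\]
be the part of $zI-z$ with nonnegative powers of $z$. Theorem \ref{thm:A} and Zhou's wall-crossing formula \cite{Zhou} give the correct form of the conjecture.

\begin{thm}\label{thm:B}
Under the same assumptions, for all $\alpha_1,\dots,\alpha_n\in H^*(X;{\mb Q})$,
\begin{equation}\label{eq:main}
\langle\alpha_1,\dots,\alpha_n\rangle^{\rm GLSM}_{g,n}=\sum_{k\ge0}\frac1{k!}\langle\alpha_1,\dots,\alpha_n,{\mf m}(-\psi),\dots,{\mf m}(-\psi)\rangle^{\rm GW}_{g,n+k}.
\end{equation}
\end{thm}

\begin{cor}\label{cor}
Consider a complete intersection model, and let $n\ge1$.
\begin{enumerate}
\item If $c_1^K(V)$ is positive on the degree of every nonconstant quasimap, then \eqref{eq:conj} holds in all genera, with the class ${\mf c}$ of \cite{TX3}.
\item If $c_1^K(V)=0$, write $I=I_0+I_1/z+O(z^{-2})$. Then
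\[
\langle\alpha_1,\dots,\alpha_n\rangle^{\rm GLSM}_{g,n}=I_0^{\,2-2g-n}\sum_{\beta\in H_2(X;{\mb Z})}q^\beta e^{\langle I_1/I_0,\beta\rangle}\langle\alpha_1,\dots,\alpha_n\rangle^{\rm GW}_{g,n,\beta}.
\]
\item For the standard model of a smooth complete intersection $X\subset{\mb P}^{N-1}$ of positive dimension, the identities \eqref{eq:conj} hold if and only if $X$ is Fano. If $X$ is not Fano, no choice of ${\mf c}$ makes them true.
\item They also fail, for every ${\mf c}$, in the toric model of the Hirzebruch surface ${\mb F}_3$, where $W=0$.
\end{enumerate}
\end{cor}

For the quintic, part (b) gives
\[
\langle1,1,{\rm pt}\rangle^{\rm GLSM}_{0,3}=\Big(\sum_{d\ge0}\frac{(5d)!}{(d!)^5}q^d\Big)^{-1}=1-120q+\cdots,
\]
whereas the right side of \eqref{eq:conj} equals $1$. Part (b) also shows that, apart from this normalization, the two theories differ exactly by the mirror map, as Tian and Xu expected.

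We do not treat nonlinear $V$, superpotentials that are nonlinear in $p$, or $n=0$. We also do not prove that ${\mf c}={\mf m}(0)$, and none of the statements above needs this.

\subsection{Comparing virtual cycles by projection}

Venugopalan \cite{Ven} proved that vortices on surfaces with cylindrical ends form a space homeomorphic to the space of quasimaps. A homeomorphism does not determine a virtual cycle, however. On a Kuranishi chart the fields are no longer holomorphic, and the term $\nabla W$ couples $x$ to the conjugate of $p$.

We use the fact that the Witten operator is an orthogonal sum of two terms, even away from its zeros. One term is $(\db_Ax,F(x))$, the holomorphic equation of a quasimap. Projecting onto this term, and projecting $x$ onto holomorphic sections of a larger bundle, maps every Kuranishi chart to one global chart of the quasimap space. These maps intertwine the Kuranishi sections exactly.

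It then suffices to show that a local degree is $1$. This degree can be computed with all nodes kept, where it is a matter of linear algebra. Across strata we need only continuity. So, in the spirit of \cite{TX3}, we prove no new gluing theorem, and we take no adiabatic limit.

For stable maps, the symplectic and algebraic virtual cycles were compared by Li--Tian \cite{LT} and Siebert \cite{Sie99}. Our Lemma \ref{lem:cone} uses the normal cone as they do. Chang--Li--Li \cite{CLL} made the corresponding comparison for narrow FJRW theory, and Chang--Li \cite{CL} removed the field $p$ algebraically. The orthogonality above is the one behind Witten's energy identity.

The series ${\mf m}(-\psi)$ and the factor $I_0^{2-2g-n}$ were found in the algebraic theory by Ciocan-Fontanine and Kim \cite{CK14,CK20}; see also \cite{CJR,Zhou}. What is new here is Theorem \ref{thm:A} and its consequences for the gauge-theoretic invariants.

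\subsection{Organization}

Section \ref{s2} recalls the equation and its Kuranishi charts. Section \ref{s3} constructs the global chart for quasimaps. Section \ref{s4} gives an abstract criterion for two virtual cycles to agree, and Section \ref{s5} verifies it and proves the theorems. The linear estimates on degenerating curves are in Appendix \ref{app}.

\section{Gauged Linear Sigma Model and Quasimaps}\label{s2}

Let $K$ be compact and connected, and let $V_0$ and $E$ be unitary representations of $K$. Shift the quadratic moment maps by a character $\theta$. Assume that the moment map of $V_0$ is proper and that $K$ acts freely on its zero level.

Let $F:V_0\to E$ be an equivariant polynomial map. Assume that $F^{-1}(0)$ is a complete intersection and that $dF$ is surjective along $F^{-1}(0)\cap V_0^{\rm ss}$. Put $V=V_0\oplus E^*$ and $W(x,p)=\langle p,F(x)\rangle$. The $R$-symmetry scales $p$, so $W$ has degree one and no spin structure is needed.

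\begin{defn}\label{def:model}
These data form a {\bf complete intersection model} if they satisfy the standing hypotheses of \cite{TX1} and $p=0$ on ${\rm Crit}\,W\cap\mu^{-1}(0)$. Thus $X=F^{-1}(0)/\!\!/G$.
\end{defn}

\subsection{The gauged Witten equation}

Fix $g,n,d$ as in Theorem \ref{thm:A}. A domain is a connected marked nodal curve $C$ whose unstable components are spheres with two special points. The complement of the special points carries a metric with cylindrical ends. Since $n\ge1$, every component has an end.

For a $K$-bundle $P$ with connection $A$, let ${\mc V}$ and ${\mc E}$ be the bundles associated with $V_0$ and $E$. The field $x$ is a section of ${\mc V}$, and $p$ is a $(1,0)$-form with values in ${\mc E}^*$. We replace $p$ by its Hermitian conjugate $w$, a $(0,1)$-form with values in ${\mc E}$.

A {\bf gauged map} $u=(A,x,w)$ is required to converge exponentially, on each end, to a point of ${\rm Crit}\,W\cap\mu^{-1}(0)$. At a node the two limits must agree in $X$. As the action is free, this identifies the two fibres of $P$ there.

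We write $\Omega^0$ and $\Omega^{0,1}$ for Sobolev spaces with a small exponential weight, so that their elements decay on the ends. The space $\Omega^0_+$ also allows constant limits, which must match at the nodes. Define
\[
D_u:\Omega^{0,1}({\mc V})\oplus\Omega^0({\mc E})\to\Omega^{0,1}({\mc E}),\qquad D_u(\eta,e)=dF_x\eta-\db_Ae.
\]
Conjugate the $p$-component of $\db_Au+\nabla W(u)$, and absorb positive constants into $w$ and the metrics. The gauged Witten equation becomes
\begin{equation}\label{eq:witten}
{\mc F}(u):=(\db_Ax,F(x))+D_u^*w=0,\qquad *F_A+\mu(u)=0,
\end{equation}
where $D_u^*w=(dF_x^*w,-\db_A^*w)$.

The operator $D_u^*$ is injective. Indeed, $dF_x^*w=0$ forces $w=0$ far out on the ends, and $\db_A^*w=0$ then forces $w=0$ everywhere. By Lemma \ref{lem:massive} the operator $D_uD_u^*$ is invertible, so we can form
\[
\Pi_u=1-D_u^*(D_uD_u^*)^{-1}D_u,
\]
the orthogonal projection onto $\ker D_u$. The chain rule gives $D_u(\db_Ax,F(x))=0$. Hence every gauged map satisfies
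\begin{equation}\label{eq:proj}
\Pi_u{\mc F}(u)=(\db_Ax,F(x)).
\end{equation}
In particular, the solutions of \eqref{eq:witten} are the vortices in $V_0$ with $F(x)=0$, together with $w=0$.

\subsection{Moduli spaces}

A solution is {\bf stable} if it has positive energy on each unstable component. Let ${\mc M}=\ov{\mc M}_{g,n}(V,d)$ be the space of stable solutions.

A {\bf stable quasimap} consists of a marked nodal curve, a holomorphic $G$-bundle $P$, and a holomorphic section $x$ of ${\mc V}$ with $F(x)=0$. The section must be semistable at all special points. If $L_\theta$ is the line bundle associated with $\theta$, then $\omega_{\log}\otimes L_\theta^{\epsilon}$ must be ample for all $\epsilon>0$.

By \cite{CKM}, the stack $Q=Q_{g,n}(X,d)$ is a proper Deligne--Mumford stack. It has a perfect obstruction theory relative to the smooth stack ${\mf B}$ of pairs $(C,P)$, with tangent complex $R\pi_*[dF_x:{\mc V}\to{\mc E}]$.

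\begin{thm}[Venugopalan \cite{Ven}]\label{thm:HK}
Sending a stable vortex to its underlying holomorphic pair gives a homeomorphism ${\mc M}\to Q$ which identifies automorphism groups.
\end{thm}

This is her theorem for the target $V_0$, restricted to the locus $F(x)=0$.

\subsection{Kuranishi charts}

We use the following features of Tian and Xu's construction; see \cite[Sections 4--5]{TX1} and \cite[Sections 4--10]{TX2}.

\begin{thm}[Tian--Xu]\label{thm:TX}
The space ${\mc M}$ has a good coordinate system of topological orbifold charts $(U_I,E_I,S_I)$ with the following properties.
\begin{enumerate}
\item A point of $U_I$ is a thickened solution. It consists of a gauged map $u$, auxiliary data and a vector $e\in E_I$, such that the left sides of \eqref{eq:witten} equal $\iota(e)$. Here $\iota$ is a linear map to smooth sections supported away from the special points, and it is compatible with coordinate changes. The section $S_I$ records $e$.
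\item If a sequence converges in $U_I$, then in suitable gauges $u$ and $\iota$ converge smoothly on compact sets, and $\iota$ has support in a fixed compact set. On each neck and end, the connection form and the difference between $(x,w)$ and a constant in ${\rm Crit}\,W\cap\mu^{-1}(0)$ are $O(e^{-\delta_0\rho})$, with all derivatives. Here $\rho$ is the distance to a fixed compact set, and the bounds and $\delta_0>0$ are uniform.
\item Near a solution $u$ with $l$ nodes, each chart receives a coordinate change from a basic chart, which is uniformized by an open subset of $U^0\times{\mb C}^l$. The second factor records the gluing parameters of the domain. The manifold $U^0$ is cut out transversally from the thickened problem in which all nodes are kept. Thus $dS:T_uU^0\to E_I$ has the kernel and cokernel of the linearized equation with these nodes, modulo gauge and reparametrization.
\item Along a coordinate change from $U_I$ to $U_J$, the section $S_J$ identifies the normal directions with $E_J/E_I$.
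\end{enumerate}
The virtual cycle is the zero locus of a small compatible transverse perturbation of the $S_I$ by multisections. It is compact for all sufficiently small perturbations.
\end{thm}

\begin{convention}\label{conv}
On a fixed domain, the linearization of \eqref{eq:witten} at a solution, together with the Coulomb gauge condition, is complex linear in the variations of $A^{0,1}$, $x$ and $w$. We orient the charts by this complex structure and by the one on the deformations of the domain. Treating $p$ as the complex variable would introduce signs, as in \cite{CL}. The negative statements of Corollary \ref{cor} hold for every orientation; see Remark \ref{rem:sign}.
\end{convention}

\section{A Global Chart for Quasimaps}\label{s3}

\subsection{An overdetermined system}

We use a resolution of the kind introduced by Behrend \cite{Beh}. Fix $m\ge\max(1,\deg F)$ and put ${\mc L}=(\omega_{\log}\otimes L_\theta)^a$. For $a$ large, at every point of $Q$ the bundle ${\mc L}$ is globally generated and
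\[
H^1({\mc L})=H^1({\mc V}\otimes{\mc L})=H^1({\mc E}\otimes{\mc L}^m)=0.
\]
Replace ${\mf B}$ by the open substack where these conditions hold.

The bundle $R=H^0({\mc L})^*\otimes{\mc L}$ has a nowhere vanishing tautological section $\one$. Put $T={\rm Sym}^mR$. We use $\one$ and $\one^m$ to regard ${\mc V}$ and ${\mc E}$ as subbundles of ${\mc V}\otimes R$ and ${\mc E}\otimes T$. A bar denotes passage to the quotients $\bar R=R/{\mc O}$ and $\bar T=T/{\mc O}$. The four bundles
\[
{\mc V}\otimes R,\qquad{\mc V}\otimes\bar R,\qquad{\mc E}\otimes T,\qquad{\mc E}\otimes\bar T
\]
have no $H^1$.

Let $F_j$ be the homogeneous parts of $F$. The formula $\tilde F(y)=\sum_jF_j(y)\one^{m-j}$ extends $F$ to a map ${\mc V}\otimes R\to{\mc E}\otimes T$. At a section $x$ of ${\mc V}$ we denote its derivative again by $dF_x$.

Let $Y$ be the total space of the bundle $H^0({\mc V}\otimes R)$ over ${\mf B}$. On $Y$ consider the bundle and section
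\[
N'=H^0({\mc V}\otimes\bar R)\oplus H^0({\mc E}\otimes T),\qquad\sigma'(y)=(\bar y,\tilde F(y)).
\]
The zero scheme of $\sigma'$ parametrizes sections of ${\mc V}$ with $F(x)=0$, so it contains $Q$ as an open substack. Shrink $Y$ so that it is Deligne--Mumford and the zero scheme is $Q$.

Over $Q$ define
\[
N_Q=\ker\big(N'|_Q\to H^0({\mc E}\otimes\bar T),\ \ (b,f)\mapsto\bar f-dF_xb\big).
\]
The displayed map is surjective. Indeed, its cokernel is that of $dF_x:H^1({\mc V})\to H^1({\mc E})$, which vanishes because $dF_x$ is generically surjective on each component. So $N_Q$ is a vector bundle, and in K-theory
\begin{equation}\label{eq:K}
T_{Y/{\mf B}}|_Q-N_Q=R\pi_*{\mc V}-R\pi_*{\mc E}.
\end{equation}

\subsection{The virtual cycle as an Euler class}

The orbifold $Y$ need not be separated, which we remedy as follows. Embed the coarse space of $Q$ in some ${\mb R}^k$ by a continuous map $\vartheta$. By a partition of unity, $\vartheta$ extends to a section over $Q$ of the sheaf of germs of continuous maps $Y\to{\mb R}^k$. This lifts $Q$ to the \'etal\'e space of that sheaf, on which $\vartheta$ is globally defined. There a small neighbourhood of $Q$ is separated, because two points near $Q$ with nearby values of $\vartheta$ lie in one orbifold chart. From now on $Y$ denotes this neighbourhood.

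Extend the surjection defining $N_Q$ smoothly to a neighbourhood of $Q$, and let $N\subset N'$ be its kernel. Choose a smooth complex linear projection ${\rm pr}:N'\to N$, and put $\sigma={\rm pr}\circ\sigma'$. We write $e(N,\sigma)$ for the pullback of the Thom class of $N$ by $\sigma$.

\begin{lemma}\label{lem:cone}
After shrinking $Y$, one has $\sigma^{-1}(0)=Q$ and
\[
e(N,\sigma)\cap[Y]=[Q]^\vir\in H_*(Q;{\mb Q}).
\]
\end{lemma}

\begin{proof}
Let $y_i$ converge to a point $x$ of $Q$. Taylor's formula, on a compact set meeting every component of the curve, gives
\[
\ov{\tilde F(y_i)}-dF_x\bar y_i=o(|\bar y_i|).
\]
So every limiting direction of $\sigma'$ lies in $N_Q$. That is, the normal cone ${\mf C}\subset N'|_Q$ of $Q$ is supported in $N_Q$.

By Siebert's formula \cite[Theorem 4.6]{Sie04}, a virtual class is obtained by capping the Segre class of ${\mf C}$ with the total Chern class of $TY-T^\vir$, and taking the part of the expected dimension. By \eqref{eq:K} this gives $[Q]^\vir=0^!_{N_Q}[{\mf C}]$.

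The statement on limiting directions also gives $|\sigma|\ge c|\sigma'|$ near $Q$, with $c>0$. This proves the first assertion.

Let $\Gamma\subset N'\times{\mb C}$ be the closure of the union of the graphs of $\sigma'/t$ for $t\neq0$. Its fibre at $t=0$ is the cycle $[{\mf C}]$. By the same inequality, ${\rm pr}$ is proper on $\Gamma$, and the image meets the zero section only over $Q$. So the graph of $\sigma$ and the cycle $[{\mf C}]$ have the same intersection with the zero section of $N$, as classes on $Q$.
\end{proof}

\section{The Abstract Comparison}\label{s4}

In this section $(U_I,E_I,S_I)$ is an oriented good coordinate system on a compact space ${\mc M}$, satisfying Theorem \ref{thm:TX}(d). Also $Y$ is an oriented smooth orbifold, and $\sigma$ is a smooth section of an oriented bundle $N$, with compact zero locus $Q$.

\begin{defn}\label{def:comp}
A {\bf comparison} consists of continuous orbifold maps $\Phi:U_I\to Y$ and continuous linear maps $\phi:E_I\to\Phi^*N$, defined near the zero loci and compatible with coordinate changes, such that the following hold.
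\begin{enumerate}
\item $\phi\circ S_I=\sigma\circ\Phi$.
\item $\Phi$ induces a homeomorphism ${\mc M}\to Q$ which identifies isotropy groups.
\item Near each $u\in{\mc M}$, every chart receives a coordinate change from a chart uniformized by $U^0\times{\mb C}^l$, and $Y$ is uniformized by $Y^0\times{\mb C}^l$, so that
\[
\Phi(a,\zeta)=(\Phi^0(a,\zeta),h_1\zeta_1,\dots,h_l\zeta_l)
\]
with continuous nowhere vanishing functions $h_j$.
\item The restrictions of $\Phi^0$ and $S_I$ to $U^0$ are differentiable at $u$, and
\[
(d\Phi^0,\phi):[\,T_uU^0\to E_I\,]\longrightarrow[\,T_{\Phi(u)}Y^0\to N\,]
\]
is a quasi-isomorphism which preserves the orientations of the determinant lines.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:abstract}
A comparison carries the virtual cycle of ${\mc M}$ to $e(N,\sigma)\cap[Y]$, in the rational homology of any neighbourhood of $Q$.
\end{prop}

\begin{proof}
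\noindent\underline{\it Step One.} Making $\phi$ surjective.

Replace $U_I$ by a neighbourhood of the zero section in $\Phi^*TY$, with fibre variable $v$. Replace $E_I$ by $E_I\oplus\Phi^*TY$ and $S_I$ by $(S_I,v)$. This does not change the virtual cycle.

Choose an exponential map on $Y$ and a connection on $N$. Using parallel transport, write
\[
\sigma(\exp_yv)=\sigma(y)+L(y,v)v,
\]
where $L$ is continuous and $L(y,0)=\nabla\sigma(y)$. Replace $\Phi$ by $\exp_\Phi v$, and replace $\phi$ by $(e,v')\mapsto\phi(e)+L(\Phi,v)v'$. Conditions (a) and (b) still hold. By (d) we have $N=\phi(E_I)+d\sigma(TY^0)$ along ${\mc M}$, so the new $\phi$ is surjective after shrinking. We keep the old notation for the new objects in Step Two.

\medskip\noindent\underline{\it Step Two.} Reduction to a local degree.

Right inverses of $\phi$ form a convex set. So the induction which constructs compatible perturbations also constructs compatible right inverses, again after shrinking. They give splittings
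\[
E_I=K_I\oplus\Phi^*N,\qquad S_I=(S_I^K,\sigma\circ\Phi),\qquad K_I=\ker\phi.
\]
Since $K_J/K_I=E_J/E_I$, we can first perturb the sections $S_I^K$ alone, by small compatible multisections, to make them transverse. Their zero locus $Z$ is a weighted oriented cycle of dimension $\dim Y$.

Let $O$ be a small neighbourhood of $Q$ with finitely many components, each meeting $Q$. On $Z\cap\Phi^{-1}(\ov O)$ the whole section $S_I$ is small. This set is therefore compact, by the argument that makes perturbed zero loci compact. Hence $\Phi_*[Z]=\lambda[O]$ in Borel--Moore homology, where $\lambda$ is locally constant.

Perturbing the second component of $S_I$ as well produces the virtual cycle. Its class is thus $\Phi^*e(N,\sigma)\cap[Z]$. By the projection formula, it remains to show that $\lambda=1$.

Fix $u\in{\mc M}$. By (a) and (b), it is the only point over $\Phi(u)$ at which $S^K=0$. So for small perturbations, the part of $Z$ over a small neighbourhood of $\Phi(u)$ lies near $u$, in a single chart. The isotropy groups agree, so $\lambda$ is the local degree at $u$ of
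\[
\Psi=(\Phi,S_I^K)
\]
on uniformizers. By Theorem \ref{thm:TX}(d), we may compute this degree in the chart of condition (c). It does not depend on the exponential map, the connection or the right inverse, because $u$ stays an isolated solution when these vary.

\medskip\noindent\underline{\it Step Three.} Computing the degree.

We return to the notation of Definition \ref{def:comp}. Use the flat exponential map and connection, and write $v=(v^0,v^\perp)\in TY^0\oplus{\mb C}^l$. Choose the right inverse with values in $E_I\oplus TY^0$. Then two of the components of $\Psi$ are $v^\perp$ and $(h_j\zeta_j)_j+v^\perp$.

Deform the $h_j$ to $1$ through nowhere vanishing functions. This creates no new solutions, and it shows that the degree equals that of the remaining components on $\{\zeta=v^\perp=0\}$.

These components are differentiable at $u$, with derivative
\[
(a,v^0)\mapsto\big(d\Phi^0a+v^0,\ \pi^K(dS_Ia,v^0)\big).
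\]
Here $\pi^K$ is the projection of $E_I\oplus TY^0$ onto the kernel of $\phi+d\sigma$. Up to signs, this is the operator obtained by splitting the mapping cone
\[
TU^0\to E_I\oplus TY^0\to N.
\]
By (d) the cone is exact, so the operator is invertible. Its sign is the sign of the induced map on determinant lines, which is positive. Hence $\lambda=1$.
\end{proof}

\section{Comparison of the Virtual Cycles and the Mirror Map}\label{s5}

We now construct a comparison from the charts of Theorem \ref{thm:TX} to the chart $(Y,N,\sigma)$ of Section \ref{s3}.

\subsection{Constructing the projection}

Let $u=(A,x,w)$ be a gauged map close to a stable solution. By Lemma \ref{lem:bundle}, the operator $\db_A$ defines a holomorphic $G$-bundle on the compact curve $C$, and this gives a point of ${\mf B}$. The field $x$ lies in $\Omega^0_+({\mc V})$.

Fix a continuous function $\beta\ge0$ on the universal curve over $\ov{\mc M}_{g,n}$ which vanishes near the special points, but not identically on any component of a fibre. The measure
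\[
\varpi=(\beta+|F_A|^2)\,{\rm vol}
\]
is finite. It is positive on an open subset of each component of $C$, since $L_\theta$ has positive degree on the unstable ones. With the Hermitian metrics of the gauge theory, it defines an inner product on $H^0({\mc L})$, hence metrics on $R$ and $T$.

For ${\mc H}={\mc V}\otimes R$ or ${\mc E}\otimes T$, let $\sP:\Omega^0_+({\mc H})\to H^0({\mc H})$ be the orthogonal projection for $\varpi$. Since $H^1({\mc H})=0$, there is a unique operator $\sG:\Omega^{0,1}({\mc H})\to\Omega^0_+({\mc H})$ with
\[
\db\sG=1,\qquad\sG\db=1-\sP.
\]
Define
\[
\Phi(u)=(C,P,y),\qquad y=\sP x=x-\sG\db_Ax\in H^0({\mc V}\otimes R).
\]
Put $B_u=\int_0^1d\tilde F_{y+t(x-y)}\,dt$, so that $F(x)-\tilde F(y)=B_u\sG\db_Ax$. Define a linear map to $N'$ by
\begin{equation}\label{eq:phi}
\phi'_u(\eta,e)=\big(-\ov{\sG\eta},\ \sP(e-B_u\sG\eta)\big).
\end{equation}
The first component is holomorphic because $\eta$ takes values in ${\mc V}$. Since $\bar x=0$ and $\tilde F(y)$ is holomorphic,
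\begin{equation}\label{eq:exact}
\phi'_u(\db_Ax,F(x))=(\bar y,\tilde F(y))=\sigma'(\Phi(u)).
\end{equation}
Finally put
\[
\phi={\rm pr}\circ\phi'_u\circ\Pi_u\circ\iota:E_I\to N,
\]
where we discard the component of $\iota$ in the curvature equation.

\begin{prop}\label{prop:comp}
The maps $(\Phi,\phi)$ form a comparison.
\end{prop}

\begin{proof}[Proof of conditions (a)--(c)]
The definitions are gauge invariant and use only $u$ and $\iota$, so they are compatible with coordinate changes. The maps are continuous by Proposition \ref{prop:cont}. Near ${\mc M}$ they lift to the separated neighbourhood chosen in Section \ref{s3}.

Condition (a) follows from \eqref{eq:proj} and \eqref{eq:exact}. For a solution we have $y=x$, so condition (b) is Theorem \ref{thm:HK}.

The stack $Y$ is smooth over the stack of nodal curves, so the gluing parameters of the nodes are part of a coordinate system on $Y$. The map $\Phi$ does not change the curve. The gluing parameters on the two sides may be normalized by different auxiliary marked points, and these depend continuously on the thickened solution. On the moduli space of curves carrying both sets of points, the two parameters of a node are reduced equations of the same divisor. Their ratio is therefore holomorphic and nowhere zero. This gives (c).
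\end{proof}

\subsection{The linearization}

\begin{proof}[Proof of condition (d)]
Fix a solution $u$ and keep all its nodes. The formulas for $\Phi$ and $\phi'_u\Pi_u$ make sense for all nearby gauged maps with these nodes. The pair $(C,P)$ depends smoothly on such a map, by the implicit function theorem in Lemma \ref{lem:bundle}. The term $\sG\db_Ax$ is differentiable at $u$, because $\sG$ is continuous and $\db_Ax$ vanishes there. Differentiating \eqref{eq:proj} and \eqref{eq:exact} therefore gives a map of deformation complexes.

By Theorem \ref{thm:TX}(c), we must show that this map is an orientation preserving quasi-isomorphism. It is the identity on deformations and automorphisms of the domain, so by the five lemma we may fix the domain. We then factor the map into three steps.

Below, ${\mf k}$ and ${\mf g}$ also denote the adjoint bundles, and $L_xf=f\cdot x$. At a special point let $T_X$ be the orthogonal complement of ${\mf g}x$ in $\ker dF_x$. Let $\Omega^0_X({\mc V})\subset\Omega^0_+({\mc V})$ consist of the sections with limits in $T_X$.

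\medskip\noindent\underline{\it Step One.} Removing $w$ and the curvature equation.

The deformation complex of \eqref{eq:witten} is
\[
\Omega^0({\mf k})\to\Omega^1({\mf k})\oplus\Omega^0_X({\mc V})\oplus\Omega^{0,1}({\mc E})\to\Omega^{0,1}({\mc V})\oplus\Omega^0({\mc E})\oplus\Omega^0({\mf k}).
\]
The linearization of ${\mc F}$ is
\[
(a,\xi,\dot w)\mapsto(\db_A\xi+a^{0,1}x,\ dF_x\xi)+D_u^*\dot w,
\]
and its first term lies in $\ker D_u$. Forget $\dot w$, discard the last summand, and apply $\Pi_u$. This maps the complex to
\begin{equation}\label{eq:c1}
\Omega^0({\mf g})\to\Omega^{0,1}({\mf g})\oplus\Omega^0_X({\mc V})\to\ker D_u.
\end{equation}

This map is a quasi-isomorphism, for two reasons. First, $D_u^*$ is an isomorphism onto $\ker\Pi_u$. Second, on imaginary gauge transformations the linearized curvature equation is, up to sign, $d_A^*d_A+L_x^*L_x$. This operator is invertible by Lemma \ref{lem:massive}. So each pair $(a,\xi)$ has a unique imaginary gauge transform on which that equation takes a prescribed value.

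Taking representatives orthogonal to the gauge orbits and to the image identifies the cohomology of \eqref{eq:c1} with the kernel and cokernel of the operator in Convention \ref{conv}. This identification is complex linear. So our orientation is the complex orientation of \eqref{eq:c1}. All the remaining maps are complex linear.

\medskip\noindent\underline{\it Step Two.} Allowing arbitrary limits.

The complex \eqref{eq:c1} is a subcomplex of
\begin{equation}\label{eq:c2}
\Omega^0_+({\mf g})\to\Omega^{0,1}({\mf g})\oplus\Omega^0_+({\mc V})\to{\mc K},
\end{equation}
where
\[
{\mc K}=\{(\eta,e)\in\Omega^{0,1}({\mc V})\oplus\Omega^0_+({\mc E})\ :\ \db e=dF_x\eta\}.
\]
Since $D_u$ is surjective, the quotient complex is the sum over the special points of
\[
{\mf g}\to V_0/T_X\to E.
\]
This is exact, because the action is free and $dF_x$ is surjective. So the inclusion is a quasi-isomorphism.

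\medskip\noindent\underline{\it Step Three.} Passing to the algebraic resolution.

The quotient $\Omega^0_+({\mf g})\to\Omega^{0,1}({\mf g})$ of \eqref{eq:c2} computes the automorphisms and deformations of $P$, and $\Phi$ is the identity on these. By the five lemma we may also fix $P$. At the solution $u$ we have $B_u=dF_x$. By \eqref{eq:phi}, what remains is the map
\[
[\,\Omega^0_+({\mc V})\to{\mc K}\,]\longrightarrow[\,H^0({\mc V}\otimes R)\to N_Q\,]
\]
given by
\[
\xi\mapsto\sP\xi,\qquad(\eta,e)\mapsto(-\ov{\sG\eta},\ e-dF_x\sG\eta).
\]
The differentials are $\xi\mapsto(\db\xi,dF_x\xi)$ and $y\mapsto(\bar y,dF_xy)$. Both kernels are $\{\xi\in H^0({\mc V}):dF_x\xi=0\}$, and $\sP$ is the identity there.

To see injectivity on cokernels, suppose that $(\eta,e)$ maps to $(\bar y,dF_xy)$. Then $\xi=y+\sG\eta$ is a section of ${\mc V}$ with $\db\xi=\eta$ and $dF_x\xi=e$.

To see surjectivity, let $(b,f)\in N_Q$ and lift $b$ to $s\in\Omega^0_+({\mc V}\otimes R)$. Changing $(b,f)$ by the differential of $\sP s$, we may assume $\sP s=0$. Put $\eta=-\db s$ and $e=f-dF_xs$. These take values in ${\mc V}$ and ${\mc E}$, because $b$ is holomorphic and $\bar f=dF_xb$. The pair lies in ${\mc K}$, and it maps to $(b,f)$ since $\sG\eta=-s$.
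\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Propositions \ref{prop:comp} and \ref{prop:abstract} and Lemma \ref{lem:cone}, the map $\Phi$ carries $[{\mc M}]^\vir$ to $[Q]^\vir$ in a small neighbourhood of $Q$. The coarse space of $X^n\times\ov{\mc M}_{g,n}$ is a neighbourhood retract. So the evaluation map of $Q$ extends to such a neighbourhood. Its composite with $\Phi$ agrees on ${\mc M}$ with the evaluation map of the charts, and the two are therefore homotopic near ${\mc M}$.
\end{proof}

\subsection{The mirror map}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Zhou's theorem \cite[Theorem 1.11.1]{Zhou} compares the virtual cycles on the two sides of each wall between stable maps and stable quasimaps. It applies to $X$, since $F^{-1}(0)$ is an affine local complete intersection with smooth semistable locus. Applied at every wall and pushed forward to $X^n\times\ov{\mc M}_{g,n}$, it states that
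\[
\sum_dq^d[Q_{g,n}(X,d)]^\vir=\sum_{k,\beta}\frac{q^\beta}{k!}\prod_{j=n+1}^{n+k}{\rm ev}_j^*{\mf m}(-\psi_j)\cap[\ov{\mc M}_{g,n+k}(X,\beta)]^\vir.
\]
Now apply Theorem \ref{thm:A} to the left side.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Write $c_1(d)=\langle c_1^K(V),d\rangle$ and give $z$ degree two. The coefficient ${\mf m}_d(z)$ of $q^d$ is homogeneous of degree $2-2c_1(d)$. By the index formula of \cite{TX3}, so is the contribution of degree $d$ to ${\mf c}$.

(a) Both ${\mf m}$ and ${\mf c}$ are multiples of the unit. A Gromov--Witten class with the unit at a forgotten marking pushes forward to zero. So the right sides of \eqref{eq:conj} and \eqref{eq:main} both reduce to the term $k=0$.

(b) Here ${\mf m}(-\psi)=I_1-(I_0-1)\psi$. Consider the terms with $j$ insertions of $I_1$. By the dilaton equation, summing over the number of insertions of $-(I_0-1)\psi$ multiplies them by $I_0^{2-2g-n-j}$. The divisor equation then sums the insertions of $I_1/I_0$ to the exponential.

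(c) Let $m_1,\dots,m_r$ be the degrees of the equations, and put $\nu=\sum m_a-N$. If $\nu<0$, part (a) applies. Suppose $\nu\ge0$. With $H$ the hyperplane class,
\[
I=\sum_{d\ge0}q^d\,\frac{\prod_a\prod_{l=1}^{m_ad}(m_aH+lz)}{\prod_{l=1}^d(H+lz)^N},\qquad{\mf m}_1(z)\equiv z^{\nu+1}\prod_am_a!\pmod H.
\]
Take $g=0$, $n=\nu+3$ and the insertions ${\rm pt},1,\dots,1$. Consider the component in $H_0(\ov{\mc M}_{0,n})$.

A primary genus zero invariant with a unit insertion vanishes unless it has three markings and degree zero. So for every ${\mf c}$, the right side of \eqref{eq:conj} has no term of positive degree in $q$. For the same reason, the coefficient of $q$ in \eqref{eq:main} comes only from $k=1$ and constant maps. It equals
\[
\prod_am_a!\int_{\ov{\mc M}_{0,\nu+4}}(-\psi)^{\nu+1}=(-1)^{\nu+1}\prod_am_a!\neq0.
\]

(d) Let $D$ be the negative section of ${\mb F}_3$, let $d$ be its homology class, and let $f$ be the fibre class. The coefficient of $q^d$ in $I$ is $D(D-z)(D-2z)/(f+z)^2$. Hence ${\mf m}_d(z)=2Dz+{\mf m}_d(0)$.

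The class $d$ is not a sum of two nonzero effective classes. So the coefficient of $q^d$ in $\langle1,1,f\rangle^{\rm GLSM}_{0,3}$ is
\[
-2\,(D\cdot f)\int_{\ov{\mc M}_{0,4}}\psi=-2.
\]
No other degree of the same area contributes, since the dimension fixes $c_1(d)$, and area and Chern number determine $d$. As in (c), the right side of \eqref{eq:conj} vanishes.
\end{proof}

\begin{rem}\label{rem:sign}
The moduli spaces used in (c) and (d) are connected. In (c), the constant quasimaps with one base point form the connected space $X\times\ov{\mc M}_{0,n+1}$. Every other point lies in $Q_{0,n}(\ell,1)$ for a line $\ell\subset X$, and this space is connected and meets the first one. In (d) the moduli space is $Q_{0,3}(D,1)$. Another orientation can therefore only change the sign of the nonzero coefficient.
\end{rem}

\appendix

\section{Linear Analysis on Degenerating Curves}\label{app}

Here we prove that $\Phi$ and $\phi$ are continuous. The methods are those of standard linear gluing.

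\subsection{Norms and convergence}

Let $u_i\to u$ be a convergent sequence of thickened solutions, with domains $C_i$ and $C$. The curve $C_i$ is obtained from $C$ by a small change of complex structure on a compact set and by replacing some nodes with long necks. Let $\rho$ be a smoothing of the distance to that compact set, and fix $0<\delta<\min(\delta_0,1)$.

Let $W^k$ have the norm $\|e^{\delta\rho}\xi\|_{W^{k,2}}$. In $W^k_+$ we split off a constant on each neck and end and measure it separately. On a finite neck this constant is the mean over the middle circle. For $k\ge2$, products are bounded in these norms, uniformly in $i$.

A section $\xi$ on $C$ gives a section $\xi^\flat$ on $C_i$, by cutting off its nonconstant part near the middle of each neck. We write $\xi_i\to\xi$ if $\|\xi_i-\xi^\flat\|\to0$. By Theorem \ref{thm:TX}(b) and since $\delta<\delta_0$, the sections $x_i$ converge in $W^k_+$. The connection forms and the obstruction sections converge in $W^k$.

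Convergence is preserved by products. It is also preserved by the inverses of uniformly invertible operators $D_i$ such that $D_i\xi^\flat\to D\xi$ for each fixed $\xi$. For the differential operators below, this last condition is clear for constants and for compactly supported sections, and it follows in general by density.

\subsection{Uniform inverses}

\begin{lemma}\label{lem:massive}
For small $\delta$, the operators $D_{u_i}D_{u_i}^*$ and $d_{A_i}^*d_{A_i}+L_{x_i}^*L_{x_i}$ from $W^{k+2}$ to $W^k$ have uniformly bounded inverses. The same operators are invertible for any single gauged map.
\end{lemma}

\begin{proof}
We claim that $\|w\|_{L^2}\le c\|D_{u_i}^*w\|_{L^2}$ uniformly. Otherwise there are $w_i$ of norm one with $D_{u_i}^*w_i\to0$. Outside a fixed compact set $dF_{x_i}$ is uniformly surjective, so the norm of $w_i$ there tends to zero. By elliptic estimates, a subsequence converges on compact sets to a nonzero element of $\ker D_u^*$. This contradicts the injectivity shown in Section \ref{s2}.

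The same argument applies to $f\mapsto(d_Af,L_xf)$. Here $L_x$ is uniformly injective outside a compact set, and a parallel section vanishing on an end is zero.

Elliptic estimates on unit balls now give uniform inverses for $\delta=0$. Conjugation by $e^{\delta\rho}$ changes the operators by $O(\delta)$.
\end{proof}

\begin{lemma}\label{lem:dbar}
Let ${\mc H}$ be a holomorphic vector bundle on a family of marked nodal curves, and let $C_i\to C$ be fibres. Let ${\mf o}$ be a finite-dimensional space of compactly supported $(0,1)$-forms which surjects onto $H^1(C,{\mc H})$. For large $i$, the operators
\[
W^{k+1}_+\oplus{\mf o}\to W^k,\qquad(\xi,\alpha)\mapsto\db\xi+\alpha
\]
have uniformly bounded right inverses.
\end{lemma}

\begin{proof}
Trivialize ${\mc H}$ holomorphically near the special points. On a neck or end, solve $\db\xi=\eta$ by Fourier series. The mode $l\neq0$ is inverted with norm $O(1/(|l|-\delta))$. The zero mode is integrated from the middle of the neck, or from infinity, with norm $O(1/\delta)$. Cutting off these solutions reduces the problem to forms supported in a fixed compact set.

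For such a form, solve the equation on $C$. Near a node with coordinates $z_\pm$, the solution is a pair of holomorphic functions $\xi_\pm(z_\pm)$ with a common value $c$ at the origin. On the neck $z_+z_-=\zeta$ use the holomorphic function $\xi_++\xi_--c$. Cut off $\xi_\mp-c$ near the outer end of the $z_\pm$ side, where it is $O(|\zeta|)$. The error is $o(1)$ times the norm of the form, so a Neumann series gives the right inverse.
\end{proof}

\subsection{Continuity of the projection}

\begin{lemma}\label{lem:bundle}
A gauged map determines a holomorphic $G$-bundle on its compact domain. For $u_i\to u$, the pairs $(C_i,P_i)$ are isomorphic to fibres of a versal family which converge to $(C,P)$. The isomorphisms converge to the identity in $W^{k+1}_+$.
\end{lemma}

\begin{proof}
Far out on an end, the connection form is small in $W^k$. The right inverse on the end from the proof of Lemma \ref{lem:dbar}, with the contraction principle, gives a complex gauge transformation which tends to $1$ and makes $\db_A$ standard there. This extends the bundle over the special points. At the nodes we use the given identification of fibres.

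Apply this transformation on $C$, and its cut-off on $C_i$. Let $\db_0$ be the resulting operator on $C$, extended to nearby curves so that it is standard on the necks. Choose ${\mf o}$ for the adjoint bundle. The operators $\db_0+\alpha$ with $\alpha\in{\mf o}$, over the deformations of $C$, form a versal family.

We have $\db_{A_i}=\db_0+b_i$ with $\|b_i\|_{W^k}\to0$. By Lemma \ref{lem:dbar} and the uniform product estimates, the implicit function theorem applies with uniform constants. It gives gauge transformations $g_i\to1$ and elements $\alpha_i\to0$ of ${\mf o}$ with $g_i^*\db_{A_i}=\db_0+\alpha_i$.
\end{proof}

\begin{prop}\label{prop:cont}
The maps $\Phi$ and $\phi$ of Section \ref{s5} are continuous.
\end{prop}

\begin{proof}
Use Lemma \ref{lem:bundle} to work in a versal family. Since $H^1$ vanishes, the spaces of holomorphic sections of ${\mc L}$, ${\mc V}\otimes R$ and ${\mc E}\otimes T$ have holomorphic frames. These frames converge in $W^{k+1}_+$. The measures $\varpi_i$ converge on compact sets and decay uniformly, so the inner products converge. Hence $\sP_i$ preserves convergence.

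By Lemma \ref{lem:dbar} with ${\mf o}=0$, the operators $(\db,\sP_i)$ are uniformly invertible. So $\sG_i$ also preserves convergence. By Lemma \ref{lem:massive}, so does $\Pi_{u_i}$. It follows that $y_i=\sP_ix_i$ and $B_{u_i}$ converge, and so does $\phi'_{u_i}\Pi_{u_i}\iota(e)$ for each $e\in E_I$.

Finally, $\Phi(u_i)$ has a unique lift to a uniformizer of $Y$ for which the identifying isomorphism is close to the identity. These lifts converge, so $\Phi$ is continuous as a map of orbifolds.
\end{proof}

\end{document}
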